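\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\DeclareMathOperator{\Scal}{S}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Bubble decomposition without energy bounds]{Bubble decomposition without energy bounds for positive solutions of a critical elliptic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We extend Struwe's decomposition to all positive solutions of $\Delta_gu+hu=u^{2^*-1}$ on a closed manifold of dimension $n\ge4$, with no bound on the energy $E$ or on the number of peaks. In dimensions $4$ and $5$, the total error tends to zero along every blowing-up sequence, so that the energy is quantized even when it tends to infinity. The error is bounded in dimension $6$, and it is $O(E^{\frac{n-6}{n-2}+\eta})$ for all $\eta>0$ in dimensions $n\ge7$. The threshold dimension and the exponent are optimal for bounded potentials. This describes all patterns of the Lin--Ni problem in dimensions $4$, $5$, and $6$, and the metrics of constant scalar curvature and large volume in any conformal class.
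\end{abstract}

\maketitle

\section{Introduction and main results}\label{Sec1}

In this paper, $(M,g)$ is a smooth, closed, connected Riemannian manifold of dimension $n\ge4$, $\Delta_g=-\mathrm{div}_g\nabla$, and $2^*=\frac{2n}{n-2}$. We study the positive solutions of
\begin{equation}\label{Eq}
\Delta_gu+hu=u^{2^*-1}\quad\text{in }M,
\end{equation}
where $h$ is a smooth function, and we call $E(u):=\int_Mu^{2^*}dv_g$ the energy of $u$. For $z=(\xi,\mu)$ and $z'=(\xi',\mu')$ in $M\times(0,1]$, the peak (or bubble) $U_z$ and the interaction $Q(z,z')$ are
$$U_z:=\bigg(\frac{\sqrt{n(n-2)}\,\mu}{\mu^2+d_g(\xi,\cdot)^2}\bigg)^{\frac{n-2}2},\qquad Q(z,z'):=\bigg(\frac{\mu\mu'}{\mu^2+\mu'^2+d_g(\xi,\xi')^2}\bigg)^{\frac{n-2}2}.$$
We denote by $\beta$ the energy of a peak in the Euclidean space. The starting point of the blow-up theory for \eqref{Eq} is the theorem of Struwe~\cite{Str}. If $(u_\varepsilon)_\varepsilon$ are positive solutions for a convergent sequence of potentials, and if their energy is bounded, then along a subsequence
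\begin{equation}\label{Struwe}
u_\varepsilon=u_0+\sum_{i=1}^kU_{z_{i,\varepsilon}}+o(1)\ \text{ in }H^1(M),\qquad E(u_\varepsilon)=E(u_0)+k\beta+o(1),
\end{equation}
and the interactions tend to zero (Bahri and Coron~\cite{BahCor}). Pointwise versions of \eqref{Struwe} are due to Druet, Hebey, and Robert~\cite{DHR} and Premoselli~\cite{Pre}. Quantitative versions in $\R^n$ are due to Ciraolo, Figalli, and Maggi~\cite{CFM}, Figalli and Glaudo~\cite{FigGla}, and Deng, Sun, and Wei~\cite{DSW}. All these results require a bound on the energy.

\smallskip
Such a bound is automatic in dimension 3 (Li and Zhu~\cite{LiZhu}), when $h<\frac{n-2}{4(n-1)}\Scal_g$ with $\Scal_g$ the scalar curvature (Druet~\cite{Dru2}), and for the Yamabe equation up to dimension 24 (Khuri, Marques, and Schoen~\cite{KMS}). In general it fails. Thizy and V\'etois~\cite{ThiVet} showed that already in dimensions 4 and 5, arbitrarily many peaks may cluster at one point. Solutions of unbounded energy for a fixed equation were found on the sphere by Chen, Wei, and Yan~\cite{CWY} for $n\ge5$ and by V\'etois and Wang~\cite{VetWan} for $n=4$. Gong and Li~\cite{GonLi} found such solutions for the Yamabe equation when $n\ge25$. These examples are sums of peaks by construction. Our purpose is to show that every positive solution has this form.

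\smallskip
For a finite, possibly empty, family $\cZ=(z_1,\dotsc,z_k)$ in $M\times(0,1]$, we set
\begin{multline*}
\cD(u,\cZ):=\Big\|u-\sum_{i=1}^kU_{z_i}\Big\|_{H^1(M)}^2+\big|E(u)-k\beta\big|\\
+\sum_{i\ne j}Q(z_i,z_j)+\sum_{i=1}^k\int_MU_{z_i}^{2^*-1}|u-U_{z_i}|\,dv_g\,.
\end{multline*}
None of these terms is divided by $k$. Our main result is the following.

\begin{theorem}\label{Th}
Let $\Lambda>0$. Let $q=2$ if $n\in\{4,5,6\}$, and let $q>2$ be arbitrary if $n\ge7$. There exists $C=C(M,g,\Lambda,q)$ with the following property. For every $h$ such that $|h|\le\Lambda$ and every positive solution $u$ of \eqref{Eq}, there exists a family $\cZ=(z_1,\dotsc,z_k)$ such that
\begin{equation}\label{Main}
\cD(u,\cZ)\le C\,\cR(u),\quad\text{where}\quad\cR(u):=\int_M(u^2+u^q)\,dv_g\,,
\end{equation}
and
\begin{equation}\label{Rates}
\cD(u,\cZ)\le\begin{cases}C\,(\max_Mu)^{-2/7}&\text{if }n=4,5,\\ C&\text{if }n=6,\\ C\,(1+E(u))^{\frac{n-6}{n-2}+q-2}&\text{if }n\ge7.\end{cases}
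\end{equation}
If $n\le6$, the same family satisfies
\begin{equation}\label{Pointwise}
\frac1C\Big(\min_Mu+\sum_{i=1}^kU_{z_i}\Big)\le u\le C\Big(\min_Mu+\sum_{i=1}^kU_{z_i}\Big)\quad\text{in }M.
\end{equation}
\end{theorem}

In dimensions 4 and 5, every sequence of solutions with bounded potentials and $\max u_\varepsilon\to\infty$ therefore satisfies \eqref{Struwe} with $u_0=0$ and with a number of peaks $k=k_\varepsilon$ which may tend to infinity. In particular, the distance from $E(u_\varepsilon)$ to $\beta\mathbb N$ tends to zero. In all dimensions, the error is negligible with respect to the energy when the latter is large. The next result shows that the quantization stops at dimension 5 and that the exponent $\frac{n-6}{n-2}$ cannot be lowered.

\begin{theorem}\label{ThSharp}
Assume that $n\ge6$. There exist $\Lambda,c>0$ such that every sufficiently large real number $E$ is the energy of a positive solution $u$ of \eqref{Eq}, for some smooth $h$ with $|h|\le\Lambda$, which satisfies $\cD(u,\cZ)\ge cE^{\frac{n-6}{n-2}}$ for all families $\cZ$.
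\end{theorem}

The potential in Theorem~\ref{ThSharp} depends on $E$. For $n\ge7$, we do not know the best exponent for a fixed potential, nor whether \eqref{Main} holds with $q=2$.

\smallskip
Theorem~\ref{Th} has a geometric form. The metric $g_u:=u^{4/(n-2)}g$ has volume $E(u)$. We let $(\Sp,g_\Sp)$ be the round $n$--sphere of volume $\beta$. For a metric $g'$, we let $\cN(g',\lambda)$ be the number of eigenvalues of $\Delta_{g'}$ less than $\lambda$, counted with multiplicity.

\begin{corollary}\label{Cor}
In the situation of Theorem~\ref{Th}, the following holds, with constants independent of $u$ and $h$.
\begin{enumerate}
\item[(i)] For every $\tau\in(0,1)$, there exist disjoint open sets $\Omega_1,\dotsc,\Omega_k\subset M$ and embeddings $\pi_i:\Omega_i\to\Sp$ such that $(1-\tau)g_u\le\pi_i^*g_\Sp\le(1+\tau)g_u$ and
$$\Vol_{g_u}\Big(M\setminus\bigcup_i\Omega_i\Big)+\sum_i\Vol_{g_\Sp}\big(\Sp\setminus\pi_i(\Omega_i)\big)\le C_\tau\cR(u).$$
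\item[(ii)] If $\lambda>0$ is not an eigenvalue of $\Delta_{g_\Sp}$, then
$$\big|\cN(g_u,\lambda)-\beta^{-1}E(u)\,\cN(g_\Sp,\lambda)\big|\le C_\lambda(1+\cR(u)).$$
\end{enumerate}
\end{corollary}

For the Yamabe equation in dimensions $n\ge25$, compactness fails by Brendle~\cite{Bre} and Brendle and Marques~\cite{BreMar}, and volume bounds fail by~\cite{GonLi}. Corollary~\ref{Cor} shows what remains true in every conformal class: a metric with a given positive constant scalar curvature and a large volume $E$ is a union of almost round and almost complete spheres, up to a set of volume $O(E^{\frac{n-6}{n-2}+\eta})$. The Morse index of $u$ is $\cN(g_u,\frac4{n-2})$, and $\frac4{n-2}$ is the first positive eigenvalue of $\Sp$. By (ii), the index lies between $(1-o(1))E/\beta$ and $(n+2+o(1))E/\beta$ as $E\to\infty$. With unspecified constants, such bounds follow from Korevaar~\cite{Kor} and the Cwikel--Lieb--Rozenblum inequality.

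\smallskip
Since no uniform coercivity is assumed, Theorem~\ref{Th} also applies to the Lin--Ni problem, in which $h\equiv\varepsilon$ is a small positive constant. We refer to Br\'ezis and Li~\cite{BreLi} for this problem on closed manifolds, and to Druet, Robert, and Wei~\cite{DRW} and Wang, Wei, and Yan~\cite{WWY} for the role of energy bounds in its Neumann version. If $n\le6$, integrating the equation and using H\"older's inequality gives $\cR(u)\le C\varepsilon^{(n-2)/2}$. Hence every pattern, whatever its energy, is a sum of peaks with $\cD(u,\cZ)\le C\varepsilon^{(n-2)/2}$. In particular, all energies lie within $C\varepsilon^{(n-2)/2}$ of a multiple of $\beta$. This is a converse to the construction of~\cite{ThiVet}, which approaches every level $k\beta$, $k\ge2$, when $n=4,5$ and $\Scal_g$ has a non-degenerate negative minimum.

\smallskip
The proof of Theorem~\ref{Th} is an induction on scales. As in the method of Schoen~\cite{Sch}, developed in~\cite{Dru2,KMS,LiZha,LiZhu}, peaks are identified by the Liouville theorem of Caffarelli, Gidas, and Spruck~\cite{CGS}, and a Pohozaev-type identity bounds the influence of the rest of the solution on each of them. The way this excludes towers of peaks in low dimensions goes back to Druet~\cite{Dru1,Dru2}. Ordering the peaks by their scales is also a familiar device when their number is fixed (see for instance~\cite{DSW,FigGla}). The difficulty here is that a peak may carry an arbitrary number of generations of smaller peaks, whose sum is not known to be small. We use convexity to give a sign to everything outside the core of a peak. We control the regions between the peaks by the Fefferman--Phong inequality, which does not see their number. Finally, a weight which is an arbitrarily small power of the scale absorbs the constants lost at each generation.

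\smallskip
Section~\ref{Sec2} states three propositions and derives Theorem~\ref{Th} from them. The one-peak estimates are proved in Section~\ref{S3} and the induction is carried out in Section~\ref{Sec4}. Section~\ref{Sec5} contains the proofs of Theorem~\ref{ThSharp} and Corollary~\ref{Cor}. The estimate between the peaks is proved in Appendix~\ref{App}.

\section{Proof of Theorem~\ref{Th}}\label{Sec2}

We write $d=d_g$, $m:=\frac{n-2}2$, and $p:=2^*-1$, so that $mp=n-m$ and $m(p-1)=2$. Unless otherwise indicated, integrals are over $M$. If $n\le6$, we set $s:=1/4$. If $n\ge7$, we set $s:=(q-2)/2$. Since lowering $q$ strengthens the result, we may assume that $s<1/m$. The positive constants $c$ and $C$ depend only on $(M,g)$, $\Lambda$, and $q$, and $X\asymp Y$ means $cY\le X\le CY$.

We set $L:=\Delta_g+\Lambda+1$ and denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the associated scalar product and norm on $H^1(M)$. Equation \eqref{Eq} reads
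$$Lu=u^p+au,\qquad 1\le a\le2\Lambda+1.$$
We denote by $G$ both the inverse of $L$ and its kernel. We recall that $G(x,y)\asymp d(x,y)^{2-n}$, that $|\nabla_xG(x,y)|\le Cd(x,y)^{1-n}$, and that $G$ is uniformly equivalent to the Newtonian kernel as $d(x,y)\to0$.

If $r\le\operatorname{diam}M$ and $J=\int_{B(x,r)}u^p$, then $u\ge cr^{2-n}J$ in $B(x,r)$, and so $J\ge cr^{-2}J^p$. With H\"older's inequality, this gives the classical bounds
\begin{equation}\label{Morrey}
\int_{B(x,r)}u^p\le Cr^m\quad\text{and}\quad\int_{B(x,r)}u\le Cr^{n-m}\qquad\forall x\in M,\ r>0.
\end{equation}
In particular, $\int u^p\le C$. We call $\ell(x):=u(x)^{-1/m}$ the scale of $u$ at $x$. For $\kappa>0$, we define
$$\cH:=\Big\{x\in M:\ \int_{B(x,\ell(x))}u^p\ge\kappa\,\ell(x)^m\Big\}.$$
Our first proposition, proved in Appendix~\ref{App}, says that the nonlinearity is small outside $\cH$.

\begin{proposition}\label{Pr1}
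If $\kappa=\kappa(M,g,\Lambda,q)$ is small enough, then
\begin{equation}\label{Form}
\int_{M\setminus\cH}u^{p-1}f^2\le\frac s{8p}\|f\|^2\qquad\forall f\in H^1(M),
\end{equation}
and $\cH$ contains every point $x$ such that $\ell(x)\le1$ and $u\le2^mu(x)$ in $B(x,\ell(x))$.
\end{proposition}

We fix such a $\kappa$. By \eqref{Morrey} and Green's formula, there exists $c_0>0$ such that
\begin{equation}\label{Lower}
\ell(x)\le C\quad\text{and}\quad u\ge c_0\,\ell(x)^m\big(\ell(x)+d(x,\cdot)\big)^{2-n}\qquad\forall x\in\cH.
\end{equation}

We set $e(\mu):=\mu^2\ln(2+1/\mu)$ if $n=4$ and $e(\mu):=\mu^2$ if $n\ge5$. For $z=(\xi,\mu)$ and $z'$ in $M\times(0,1]$, standard computations give
\begin{equation}\label{Standard}
\begin{gathered}
\int U_z^2\asymp e(\mu),\qquad\Big|\int U_z^{2^*}-\beta\Big|+\big|\|U_z\|^2-\beta\big|\le Ce(\mu),\\
|\langle U_z,U_{z'}\rangle|+\int U_z^pU_{z'}\le CQ(z,z').
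\end{gathered}
\end{equation}
We measure how well $U_z$ fits $u$ by
$$\delta(z):=\int U_z^p|u-U_z|\quad\text{and}\quad D(z):=\delta(z)+e(\mu).$$
The following one-peak estimates are proved in Section~\ref{S3}.

\begin{proposition}\label{Pr2}
For all $z\in M\times(0,1]$, we have $G(U_z^p)\asymp U_z$, $G(U_z)\le CU_z$, and
\begin{equation}\label{Source}
\int U_z\big(|u^p-U_z^p|+u\big)\le CD(z).
\end{equation}
\end{proposition}

Given a large number $A$, we set $R:=\ln A$ and
$$\omega(x):=\begin{cases}e(\ell(x))&\text{if }n\le6,\\[2pt] \displaystyle\ell(x)^{2ms}\int_{B(x,R\ell(x))}u^q&\text{if }n\ge7.\end{cases}$$
By \eqref{Lower}, with a constant independent of $A$,
\begin{equation}\label{OmegaLower}
\omega(x)\ge c\,e(\ell(x))\qquad\forall x\in\cH.
\end{equation}
Splitting according to the dyadic values of $\ell$, we also find that for $\gamma,t>0$ and $y'\in M$,
\begin{equation}\label{Fubini}
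\int_{\{y:\ \ell(y)\le t,\ d(y,y')\le R\ell(y)\}}\ell(y)^{\gamma-n}\,dv_g(y)\le C_\gamma R^nt^\gamma.
\end{equation}
The main step is the local estimate below, which is proved in Section~\ref{Sec4}.

\begin{proposition}\label{Pr3}
There exist $K_0$ and $A_0$, depending only on $(M,g)$, $\Lambda$, and $q$, such that the following holds for all $A\ge A_0$. If $x\in\cH$ and $\omega(x)\le A^{-2}$, then there exists $z=(\xi,\mu)\in M\times(0,1]$ such that
\begin{equation}\label{Attached}
d(x,\xi)\le K_0\ell(x),\qquad K_0^{-1}\ell(x)\le\mu\le K_0\ell(x),
\end{equation}
and $\delta(z)\le A\,\omega(x)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Th}]
We write $\cR=\cR(u)$ and $E=E(u)$.

\smallskip\noindent\emph{Step 1: choice of the peaks.}
Let $\cG:=\{x\in\cH:\omega(x)\le A^{-2}\}$. For $x\in\cG$, let $z(x)$ be given by Proposition~\ref{Pr3}. By \eqref{OmegaLower},
\begin{equation}\label{Dsmall}
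D(z(x))\le CA\,\omega(x)\le C/A.
\end{equation}
Given a small number $Q_0>0$, we choose a maximal family of points $x_i\in\cG$ such that the parameters $z_i=(\xi_i,\mu_i):=z(x_i)$ satisfy $Q_{ij}:=Q(z_i,z_j)\le Q_0$ for $i\ne j$. This family is finite because $u$ is bounded. We write $U_i=U_{z_i}$ and $D_i=D(z_i)$, and we define
$$F_j:=\big\{y\in B(\xi_j,\mu_j):\ U_j(y)/2\le u(y)\le2U_j(y)\big\}.$$
If $F_i$ meets $F_j$, then $\mu_i\asymp\mu_j$ and $d(\xi_i,\xi_j)\le\mu_i+\mu_j$, so that $Q_{ij}\ge c$. Hence the sets $F_j$ are disjoint if $Q_0$ is small.

Let $i\ne j$. On $B(\xi_j,\mu_j)$, we have $U_j\asymp\mu_j^{-m}$ and $U_i/U_j\ge cQ_{ij}$. On the same ball, the mean values of $U_i/U_j$ and $|u/U_j-1|$ are at most $CQ_{ij}$ and $CD_j$ respectively. We can therefore fix $Q_0$ small and $A$ large so that each of the sets $F_j$ and $\{U_i\le U_j/4\}$ fills three quarters of $B(\xi_j,\mu_j)$. For the rest of this proof, the constants may depend on these choices. On the intersection of the two sets, we have $u\ge2U_i$ and $U_i|u^p-U_i^p|\ge cQ_{ij}\mu_j^{-n}$. Summing over $j$ and using \eqref{Source}, we get
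\begin{equation}\label{Inter}
\sum_{j\ne i}Q_{ij}\le CD_i\qquad\forall i.
\end{equation}
We also get
\begin{equation}\label{LowerSum}
u\ge\sum_jG(u^p\one_{F_j})\ge c\sum_jU_j.
\end{equation}
By maximality, every $x\in\cG$ satisfies $Q(z(x),z_i)>Q_0$ for some $i$. For this $i$ and a constant $K_1\ge2$,
\begin{equation}\label{Cover}
\mu_i\asymp\ell(x),\qquad d(x,\xi_i)\le C\ell(x),\qquad u(x)\le K_1U_i(x).
\end{equation}

\smallskip\noindent\emph{Step 2: summation of the local errors.} We claim that
\begin{equation}\label{Sum}
\sum_iD_i+\int_{\cH\setminus\cG}u^{2^*}\le C\cR.
\end{equation}
If $n\le6$, then $D_i\le Ce(\mu_i)\le C\int U_i^2$, and $u\le C$ on $\cH\setminus\cG$. Thus \eqref{Sum} follows from \eqref{LowerSum}.

Let now $n\ge7$. Since $Q_{ij}\le Q_0$, the balls $B(x_i,R\ell(x_i))$ for which $\ell(x_i)$ lies in a given dyadic interval have bounded overlap. Summing a geometric series over these intervals, we obtain $\sum_iD_i\le C\sum_i\omega(x_i)\le C\int u^q$. Moreover, since $u^{2^*}=\ell^{-n}$ and $\ell\le C$ on $\cH$, Fubini's theorem and \eqref{Fubini} give
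$$\int_{\cH\setminus\cG}u^{2^*}\le A^2\int_\cH\ell^{-n}\omega\le C\int u^q.$$

\smallskip\noindent\emph{Step 3: proof of \eqref{Main}.}
Let $S:=\{u>K_1U_i\text{ for all }i\}$. We set
$$W:=K_2\sum_iG(U_i^p)\quad\text{and}\quad w:=(u-W)_+,$$
where the constant $K_2$ is such that $W\ge K_1\sum_iU_i$. Then $w$ vanishes outside $S$. In particular, it vanishes on $\cG$ by \eqref{Cover}. On $S$, we have $u^p\le2|u^p-U_i^p|$ for every $i$, so that \eqref{Source} and \eqref{Sum} give $\int_Su^pW\le C\cR$. Since $LW\ge0$, we have
$$\|w\|^2=\langle u-W,w\rangle\le\int u^pw+C\cR.$$
From \eqref{Form} and \eqref{Sum}, we deduce
$$\int u^pw\le\int u^{p-1}w^2+\int_Su^pW\le\frac18\|w\|^2+C\cR\le\frac18\int u^pw+C\cR.$$
It follows that $\int_Su^{2^*}\le\int u^pw+\int_Su^pW\le C\cR$. On the other hand,
$$\int_{\{u\le K_1U_i\}}u^{2^*}\le\int U_i^{2^*}+C\delta(z_i)\le\beta+CD_i.$$
Therefore $E\le k\beta+C\cR$. By \eqref{Standard} and \eqref{Source}, both $\|U_i\|^2$ and $\langle u,U_i\rangle=\int(u^p+au)U_i$ are equal to $\beta+O(D_i)$. Expanding the square and using \eqref{Standard}, \eqref{Inter}, and \eqref{Sum}, we obtain
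$$0\le\Big\|u-\sum_iU_i\Big\|^2=E-k\beta+O(\cR).$$
This bounds the first two terms of $\cD(u,\cZ)$ by $C\cR$. The last two are bounded by \eqref{Inter} and \eqref{Sum}.

\smallskip\noindent\emph{Step 4: proof of \eqref{Rates}.}
If $n\ge6$, then $p\le2\le q\le p+1$. H\"older's inequality and \eqref{Morrey} give $\cR\le C(E^{2-p}+E^{q-p})$, and $2-p=\frac{n-6}{n-2}$.

If $n\le5$, then $\cR\le C(\int u^p)^{2/p}\le C$, and we may assume that $\max u$ is large. A maximum point $x$ then belongs to $\cG$ by Proposition~\ref{Pr1}. Since $U_{z(x)}\ge c\ell(x)^m$ in $M$, it follows from \eqref{Source} and \eqref{Dsmall} that
$$\int u^p\le\int U_{z(x)}^p+C\ell(x)^{-m}D(z(x))\le C\ell(x)^{-m}e(\ell(x)).$$
The right-hand side is at most $C(\max u)^{-1/3}$ if $n=5$ and $C\ln(\max u)/\max u$ if $n=4$. In both cases, $\cR\le C(\max u)^{-2/7}$.

\smallskip\noindent\emph{Step 5: proof of \eqref{Pointwise}.}
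Let $n\le6$. The lower bound follows from \eqref{LowerSum}. The function
$$r(y):=\min\big\{1,\ \min_i(\mu_i+d(\xi_i,y))\big\}$$
is $1$--Lipschitz. Let $y$ be a maximum point of $r/\ell$. If the maximum is large, then $\ell(y)$ is small and $u\le2^mu(y)$ in $B(y,\ell(y))$. Hence $y\in\cG$ by Proposition~\ref{Pr1}, and $r(y)\le C\ell(y)$ by \eqref{Cover}. This proves that $r^mu\le C$ in $M$. By the Harnack inequality, for every $y\in M$, the value $u(y)$ is thus at most $C$ times the mean value of $u$ on $B(y,r(y)/4)$.

If $r(y)=1$, then $u(y)\le C$. Otherwise $r(y)=\mu_i+d(\xi_i,y)$ for some $i$, and the mean value of $G(\cdot,y')$ on $B(y,r(y)/4)$ is at most
$$C\big(r(y)+d(y,y')\big)^{2-n}\le C\mu_i^{-m}U_i(y').$$
Averaging the identity $u=G(U_i^p)+G(u^p-U_i^p+au)$ and using \eqref{Source}, we find $u(y)\le CU_i(y)+C\mu_i^{-m}e(\mu_i)$. Since $m\le2$, this shows that $u\le C(1+\max_iU_i)$ in $M$. Consequently $Lu\le C\sum_iU_i^p+Cu$, and so $u\le C\sum_iU_i+CGu$. We iterate this inequality. Since $G(U_i)\le CU_i$ and $G^n$ has a bounded kernel, we get $u\le C\sum_iU_i+C\int u$. Finally, $Lu\ge u$ gives $\int u\le C\min u$. This completes the proof of Theorem~\ref{Th}.
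\end{proof}

\section{Proof of the one-peak estimates}\label{S3}

We fix $z=(\xi,\mu)\in M\times(0,1]$, and we write $U=U_z$ and
$$\rho:=\mu+d(\xi,\cdot),\qquad Y:=\frac{d(\xi,\cdot)^2-\mu^2}{d(\xi,\cdot)^2+\mu^2},\qquad P:=G(U^p),\qquad Z:=p\,G(U^pY).$$
Note that $U\asymp\mu^m\rho^{2-n}$ and $\mu\partial_\mu U=mUY$. Direct integration against $d^{2-n}$ gives, for $K\ge1$,
\begin{equation}\label{Green}
P\asymp U,\qquad G(U)\le C\rho U,\qquad G\big(U^p\one_{M\setminus B(\xi,K\mu)}\big)\le CK^{-2}U.
\end{equation}
Let $\chi$ be a cutoff function of $d(\xi,\cdot)$ at a fixed radius less than the injectivity radius. In normal coordinates, $\Delta_g$ differs from the Euclidean Laplacian by $O(r\partial_r)$ on radial functions. Hence $L(\chi U)=U^p+O(U)$ and $L(\chi UY)=pU^pY+O(U)$. Since $(1-\chi)U\le C\mu^m\le CG(U)$, we obtain
\begin{equation}\label{Compare}
|P-U|+|Z-UY|\le CG(U),\qquad\int U^pG(U)=\int UP\le Ce(\mu).
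\end{equation}

\begin{proof}[Proof of Proposition~\ref{Pr2}]
The first two assertions are contained in \eqref{Green}. Testing the equation with $P$ and using \eqref{Compare}, we find
$$\int P\,(u^p-U^p+au)=\int U^p(u-P)\le CD(z).$$
On the other hand, $(U^p-u^p)_+\le pU^{p-1}|u-U|$, so that $\int P(U^p-u^p)_+\le C\delta(z)$. Since $a\ge1$ and $P\asymp U$, this proves \eqref{Source}.
\end{proof}

We also need a Pohozaev-type inequality. It concerns the remainder
\begin{equation}\label{DefN}
N:=u^p-U^p-pU^{p-1}(u-U)+au,
\end{equation}
which is nonnegative by convexity.

\begin{lemma}\label{Poho}
If $\mu$ is smaller than a constant depending only on $(M,g)$ and $\Lambda$, then
$$\int_MNU\le C\int_{B(\xi,2\mu)}NU+Ce(\mu)+C\mu^{\frac m{n+1}}\delta(z).$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Poho}]
By \eqref{Green}, we have $|Z|\le CU$. We claim that $Z\ge cU$ outside $B(\xi,2\mu)$ when $\mu$ is small. On this set, $Y\ge3/5$. By \eqref{Green} and \eqref{Compare}, the claim holds where $\rho\le\rho_0$, for a small constant $\rho_0$. Let $V$ be the Euclidean peak of center 0 and scale 1. The Euclidean integral of $U^p$ is $\mu^m\int_{\R^n}V^p$. Differentiating in $\mu$, we see that the Euclidean integral of $pU^pY$ has the same value. Hence
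$$Z=\mu^m\Big(\int_{\R^n}V^p+o(1)\Big)G(\xi,\cdot)$$
uniformly on $\{\rho\ge\rho_0\}$ as $\mu\to0$. This proves the claim.

Since $N\ge0$, it remains to estimate $\int NZ$. From $\int ZLu=p\int uU^pY$, we get
$$\int NZ=p\int uU^{p-1}(UY-Z)+(p-1)\int U^pZ.$$
The Euclidean integral of $U^{p+1}Y$ vanishes by scale invariance, so that $\int U^{p+1}Y=O(\mu^2)$. With \eqref{Green} and \eqref{Compare}, this gives
$$\Big|\int NZ\Big|\le Ce(\mu)+C\int\rho\,U^p|u-U|.$$
The set $\{\rho\le\mu^{m/(n+1)}\}$ contributes at most $\mu^{m/(n+1)}\delta(z)$ to the last integral. On its complement, $\rho U^p\le C\mu^{m+2}\rho^{-n-1}\le C\mu^2$, while $\int|u-U|\le C$ by \eqref{Morrey}. The lemma follows.
\end{proof}

\section{Proof of the local estimate}\label{Sec4}

For $\sigma=(y,\lambda)\in\R^n\times(0,\infty)$, let $V_\sigma$ be the Euclidean peak of center $y$ and scale $\lambda$. By~\cite{CGS}, these are the only positive smooth solutions of $\Delta V=V^p$ in $\R^n$. Suppose that $V_\sigma\ge c_0(1+|\cdot|)^{2-n}$, with $c_0$ as in \eqref{Lower}. Looking at the origin and at infinity, we see that $\sigma$ lies in a fixed compact set. We choose $K_0$ so that this set is contained in the interior of
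$$\Sigma:=\big\{(y,\lambda):\ |y|\le K_0,\ K_0^{-1}\le\lambda\le K_0\big\}.$$

\begin{proof}[Proof of Proposition~\ref{Pr3}]
Suppose that the result is false. Then for a sequence of numbers $A\to\infty$, there exist a potential $h$, a solution $u$, and a point $x\in\cH$ with $\omega(x)\le A^{-2}$, such that
\begin{equation}\label{Contra}
\delta(z)>A\,\omega(x)\quad\text{for all $z$ satisfying \eqref{Attached}.}
\end{equation}
We omit the index of the sequence and pass freely to subsequences. The constants in this proof do not depend on $A$. Each $u$ is bounded, so we may choose $x$ such that the conclusion of the proposition holds at every $y\in\cH$ with $\omega(y)\le A^{-2}$ and $\ell(y)\le\ell(x)/2$.

We write $\ell_0=\ell(x)$ and $\omega_0=\omega(x)$. By \eqref{OmegaLower}, $\ell_0\to0$. For a function $f$ on $M$, we set $\hat f(y):=\ell_0^mf(\exp_x(\ell_0y))$. On the Euclidean balls $B_K=B(0,K)$, we use the rescaled metric $\hat g$, which converges smoothly to the Euclidean metric. We have
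\begin{equation}\label{Rescaled}
\Delta_{\hat g}\hat u=\hat u^p+O(\ell_0^2\hat u)\quad\text{and}\quad\hat u\ge c_0(1+|\cdot|)^{2-n}.
\end{equation}

\smallskip\noindent\emph{Step 1: the smaller peaks.}
For a constant $\theta\in(0,1/2)$ chosen below and for fixed $K\ge1$, we define
$$\cC_K:=\big\{y\in\cH\cap B(x,K\ell_0):\ \ell(y)\le\theta\ell_0\big\},\qquad I_K:=\int_{\cC_K}\Big(\frac{\ell}{\ell_0}\Big)^{m(1-s)}\ell^{-n}.$$
Thus $I_K$ is the integral of $\hat u^{p+s}$ over the rescaled set $\cC_K$. We claim that
\begin{equation}\label{Children}
I_K=o(A\omega_0),\quad\text{and in particular}\quad I_K\to0.
\end{equation}
Let $y\in\cC_K$. As soon as $R\ge2K$, we have $B(y,R\ell(y))\subset B(x,R\ell_0)$ and $\omega(y)\le\omega_0$. By our choice of $x$ and by \eqref{OmegaLower}, there exists $z'=(\xi',\mu')$ which satisfies \eqref{Attached} at the point $y$ and $D(z')\le CA\omega(y)$. The set $B(x,\ell_0)\setminus B(\xi',\ell_0/2)$ has volume at least $c\ell_0^n$, and on this set
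$$u\ge c\ell_0^{-m}\quad\text{and}\quad c_K\ell(y)^m\ell_0^{2-n}\le U_{z'}\le C\ell(y)^m\ell_0^{2-n}.$$
We fix $\theta$ so small that these bounds imply $u\ge2U_{z'}$ there. Then \eqref{Source} gives
\begin{equation}\label{Key}
\Big(\frac{\ell(y)}{\ell_0}\Big)^m\le C_KA\,\omega(y)\qquad\forall y\in\cC_K.
\end{equation}

If $n\le6$, the function $t^{-m}e(t)$ is nondecreasing, and \eqref{Key} yields $1\le C_KAe(\ell_0)\le C_K/A$. Thus $\cC_K$ is empty for large $A$.

If $n\ge7$, then \eqref{Key} first gives $\ell\le C_KA^{-1/m}\ell_0$ on $\cC_K$. Using \eqref{Key} again, followed by Fubini's theorem and \eqref{Fubini}, we obtain
\begin{align*}
I_K&\le C_KA\,\ell_0^{ms}\int_{\cC_K}\ell(y)^{ms-n}\Big(\int_{B(y,R\ell(y))}u^q\Big)dv_g(y)\\
&\le C_KA\,\ell_0^{ms}R^n\big(A^{-1/m}\ell_0\big)^{ms}\int_{B(x,R\ell_0)}u^q=C_K(\ln A)^nA^{-s}A\omega_0.
\end{align*}
This proves \eqref{Children}.

\smallskip\noindent\emph{Step 2: an energy inequality.}
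For $b\ge1$, let $\varphi_b(t):=\min(t,bt^s)$, so that $s\varphi_b\le t\varphi_b'\le\varphi_b$. Let $w$ be a positive Lipschitz function on $B_K$ such that
\begin{equation}\label{Sub}
w\le\hat u+C_K\quad\text{and}\quad\Delta_{\hat g}w\le(p\hat u^{p-1}+C_K)w\quad\text{weakly}.
\end{equation}
Let $0\le\chi\le1$ be a Lipschitz function with compact support in $B_K$, and set $f:=\chi\sqrt{w\varphi_b(w)}$. We claim that, with constants independent of $b$,
\begin{equation}\label{Cacc}
\int_{B_K}\big(|\nabla f|^2+\hat u^{p-1}f^2\big)\le C_K\int_{B_K}w\varphi_b(w)\big(\chi^2+|\nabla\chi|^2\big)+C_Kb\,I_K.
\end{equation}
Indeed, testing \eqref{Sub} with $\chi^2\varphi_b(w)$ and using Young's inequality gives
$$\frac s2\int_{B_K}\chi^2\frac{\varphi_b(w)}w|\nabla w|^2\le\int_{B_K}(p\hat u^{p-1}+C_K)f^2+\frac2s\int_{B_K}w\varphi_b(w)|\nabla\chi|^2.$$
Since $|\nabla f|^2\le2\chi^2w^{-1}\varphi_b(w)|\nabla w|^2+2w\varphi_b(w)|\nabla\chi|^2$, it follows that
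$$\int_{B_K}|\nabla f|^2\le\frac{4p}s\int_{B_K}\hat u^{p-1}f^2+C_K\int_{B_K}w\varphi_b(w)\big(\chi^2+|\nabla\chi|^2\big).$$
We split the integral of $\hat u^{p-1}f^2$ into three parts. By \eqref{Form}, the part which comes from $M\setminus\cH$ is at most $\frac s{8p}\int_{B_K}|\nabla f|^2+C\int_{B_K}f^2$. On the part which comes from $\cH\setminus\cC_K$, we have $\hat u\le\theta^{-m}$. On the part which comes from $\cC_K$, we have $\hat u^{p-1}f^2\le C_Kb\,\hat u^{p+s}$. This proves \eqref{Cacc}.

\smallskip\noindent\emph{Step 3: convergence to a peak.}
We apply \eqref{Cacc} with $w=\hat u$ and $\chi=\zeta^{n/2}$, where $\zeta$ is a cutoff function equal to 1 on $B_{K/2}$. Then $\chi^2+|\nabla\chi|^2\le C\zeta^{n-2}$. On the set where $\hat u^{p-1}\zeta^2$ exceeds a large constant depending on $K$, the first integral on the right-hand side of \eqref{Cacc} is absorbed by the left-hand side. Elsewhere, its integrand is at most $C\hat u^2\zeta^{n-2}=C(\hat u^{p-1}\zeta^2)^m\le C_K$. By \eqref{Children}, for every fixed $b$,
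\begin{equation}\label{Bound}
\limsup\int_{B_{K/2}}\Big(\big|\nabla\sqrt{\hat u\varphi_b(\hat u)}\big|^2+\hat u^p\varphi_b(\hat u)\Big)\le C_K.
\end{equation}
Taking $b=1$ and using Rellich's theorem, we see that $\hat u$ converges almost everywhere and is bounded in $L^{p+s}_{\rm loc}(\R^n)$. Hence it converges in $L^p_{\rm loc}(\R^n)$ to a distributional solution $V$ of $\Delta V=V^p$. Passing to the limit in \eqref{Bound} and then letting $b\to\infty$, we get $V\in H^1_{\rm loc}(\R^n)$. Thus $V$ is smooth by the Br\'ezis--Kato theorem~\cite{BreKat}. By \eqref{Rescaled} and~\cite{CGS}, $V=V_{\sigma_0}$ for some $\sigma_0$ in the interior of $\Sigma$.

The parameters satisfying \eqref{Attached} are the $z_\sigma:=(\exp_x(\ell_0y),\ell_0\lambda)$ with $\sigma=(y,\lambda)\in\Sigma$. By \eqref{Morrey} and a dyadic decomposition, the set $M\setminus B(x,K\ell_0)$ contributes at most $CK^{-m-2}$ to $\delta(z_\sigma)$. Therefore
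$$\delta(z_\sigma)\longrightarrow\int_{\R^n}V_\sigma^p|V-V_\sigma|\quad\text{uniformly in }\sigma\in\Sigma,$$
and the limit vanishes only at $\sigma_0$. From now on, $\sigma$ is a minimum point of $\delta(z_\sigma)$ in $\Sigma$, and we write $z_\sigma=(\xi,\mu)$, $U=U_{z_\sigma}$, and $\delta=\delta(z_\sigma)$. By \eqref{OmegaLower}, \eqref{Contra}, and \eqref{Children},
\begin{equation}\label{Orders}
\sigma\to\sigma_0,\qquad0<\delta\to0,\qquad e(\mu)=o(\delta),\qquad I_K=o(\delta).
\end{equation}

\smallskip\noindent\emph{Step 4: the nonlinear remainder.}
With $N$ as in \eqref{DefN}, we claim that
\begin{equation}\label{Nsmall}
\int NU=o(\delta).
\end{equation}
Since $(1+s)(n-2)<n$, the bounds on $G$ and Minkowski's inequality give
\begin{equation}\label{Potential}
\big\|\widehat{GF}\big\|_{L^{1+s}(B_K)}+\big\|\nabla\widehat{GF}\big\|_{L^1(B_K)}\le C_K\int U|F|\qquad\forall F\in L^1(M).
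\end{equation}
We take $K=6K_0$ and $w:=|\hat u-\hat U|+\ell_0^2$. Since $\Delta_{\hat g}\hat U=\hat U^p+O(\ell_0^2)$, Kato's inequality shows that $w$ satisfies \eqref{Sub}. By \eqref{Compare}, we have $|u-U|\le CG(|u^p-U^p|+u+U)$. Hence \eqref{Standard}, \eqref{Source}, \eqref{Orders}, and \eqref{Potential} give $\|w\|_{L^{1+s}(B_K)}\le C\delta$. Applying \eqref{Cacc} with $b=1$, we obtain
$$\int_{B_{K/2}}\hat u^{p-1}w\min(w,w^s)\le C\delta^{1+s}+CI_K=o(\delta).$$
On $B_K$, we have $\hat u\ge c$ and $\hat U\asymp1$. Distinguishing the cases $w\le1$ and $w\ge1$, we see that
$$\hat u^p-\hat U^p-p\hat U^{p-1}(\hat u-\hat U)\le C\hat u^{p-1}w\min(w,1).$$
As $B(\xi,2\mu)\subset B(x,K\ell_0/2)$, it follows that $\int_{B(\xi,2\mu)}NU\le o(\delta)+C\ell_0^2=o(\delta)$. Lemma~\ref{Poho} now yields \eqref{Nsmall}.

\smallskip\noindent\emph{Step 5: the linear limit.}
We set $|f|_*:=\int U^p|f|$. By \eqref{Green} and the symmetry of $G$, for $K\ge2K_0$,
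\begin{equation}\label{Tight}
|GF|_*\le C\int U|F|\quad\text{and}\quad\big|\one_{M\setminus B(x,K\ell_0)}GF\big|_*\le CK^{-2}\int U|F|.
\end{equation}
Let $\phi:=(u-U)/\delta$ and $\psi:=p\,G(U^{p-1}\phi)$. Then $|\phi|_*=1$ and
$$\delta(\phi-\psi)=G(U^p)-U+GN.$$
By \eqref{Compare}, \eqref{Orders}, \eqref{Nsmall}, and \eqref{Tight}, we have $|\phi-\psi|_*\to0$. By \eqref{Potential}, the functions $\hat\psi$ are precompact in $L^1_{\rm loc}(\R^n)$. Hence $\hat\phi$ and $\hat\psi$ converge in $L^1_{\rm loc}(\R^n)$ to the same function $\phi_0$, and
\begin{equation}\label{Tail}
\limsup\big|\one_{M\setminus B(x,K\ell_0)}\phi\big|_*\le CK^{-2}.
\end{equation}
In view of \eqref{Tight} and \eqref{Tail}, we may pass to the limit in the definition of $\psi$. We find that $V^p\phi_0\in L^1(\R^n)$ and that $\phi_0$ is the Newtonian potential of $pV^{p-1}\phi_0$.

The metric $V^{4/(n-2)}|dy|^2$ identifies $\R^n\cup\{\infty\}$ with $\Sp$, whose conformal Laplacian is $\Delta_{g_\Sp}+1$. Thus $v:=\phi_0/V$ belongs to $L^1(\Sp)$ and satisfies $v=p(\Delta_{g_\Sp}+1)^{-1}v$. Since $p-1$ is the first positive eigenvalue of $\Sp$, the function $v$ is a spherical harmonic of degree one. Equivalently, $\phi_0$ is the derivative of $\sigma\mapsto V_\sigma$ at $\sigma_0$ in some direction $\sigma_1\in\R^{n+1}$.

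Let $\sigma':=\sigma+\delta\sigma_1$, which belongs to $\Sigma$ for large $A$, and let $U':=U_{z_{\sigma'}}$. The functions $(U'-U)/\delta$ are bounded by $CU$ in $M$, and after rescaling they converge locally uniformly to $\phi_0$. Using \eqref{Tail}, we conclude that
$$\delta(z_{\sigma'})\le C|u-U'|_*=C\delta\,\big|\phi-(U'-U)/\delta\big|_*=o(\delta).$$
This contradicts the minimality of $\delta$ and proves Proposition~\ref{Pr3}.
\end{proof}

\section{Proofs of Theorem~\ref{ThSharp} and Corollary~\ref{Cor}}\label{Sec5}

\begin{proof}[Proof of Theorem~\ref{ThSharp}]
Here $m\ge2$ and $p\le2$. We fix a large number $T$, and then let $k$ be a large integer. We choose disjoint balls $B(\xi_i,2r)$, $1\le i\le k$, with $r=ck^{-1/n}$. We set $\mu:=k^{-1/m}$, so that $\mu^m\asymp r^n$ and $k\mu^2=k^{\frac{n-6}{n-2}}\ge1$. Let $U_i:=U_{(\xi_i,\mu)}$ and $\chi_i:=\chi(d(\xi_i,\cdot)/r)$, where $\chi$ is a smooth cutoff function equal to 1 on $[0,1]$ and supported in $[0,2)$. For $t\in[T,3T]$, we define
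$$u:=1+(1+t\mu^2)\sum_{i=1}^k\chi_iU_i\quad\text{and}\quad h:=\frac{u^p-\Delta_gu}u.$$
In $B(\xi_i,r)$, we have $\Delta_gU_i=U_i^p+O(U_i)$. Since $\mu^2U_i^{p-1}\le C$ and $p\le2$, this gives
$$|u^p-\Delta_gu|\le C\big(T\mu^2U_i^p+U_i^{p-1}+U_i+1\big)\le CTu.$$
Outside the balls $B(\xi_i,r)$, we have $1\le u\le C$ and $|\Delta_gu|\le C\mu^mr^{-n}\le C$. Hence $u$ solves \eqref{Eq} with $|h|\le CT$.

Since $\int U_i^p\le C/k$ and $\int(\chi_iU_i)^{2^*}=\beta+O(\mu^2)$, we have
$$E(u)=k\beta+\big(2^*\beta t+O(1)\big)k^{\frac{n-6}{n-2}},$$
where $O(1)$ is bounded independently of $T$ once $k$ is large. The energy is continuous in $t$. If $T$ is large, the intervals of energies obtained for $k$ and $k+1$ overlap for all large $k$, and so they cover a half-line.

We claim that $\delta(z)\ge\mu^2$ for all $z=(\xi,\lambda)\in M\times(0,1]$ when $k$ is large. Otherwise, along a sequence $k\to\infty$, the mean value of $|u/U_z-1|$ on $B(\xi,\lambda)$ tends to zero. Since $u\to1$ in measure and no peak is constant on a ball, we have $\lambda\to0$. Since $u\le C\mu^{-m}$, we have $\lambda\ge c\mu$. Moreover, half of $B(\xi,\lambda)$ lies in $\{u\ge c\lambda^{-m}\}$, which is covered by the balls $B(\xi_i,C\sqrt{\mu\lambda})$. Hence
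$$\lambda^n\le C(1+\lambda^nr^{-n})(\mu\lambda)^{n/2}.$$
As $\mu^{n/2}r^{-n}\to0$, it follows that $\lambda\le C\mu$ and $d(\xi,\xi_i)\le C\mu$ for some $i$.

We now rescale at $(\xi_i,\mu)$. The parameter $z$ becomes $(0,1)+\sigma$, where $\sigma\to0$ because $\delta(z)\to0$. With $V=V_{(0,1)}$, the function $u-U_z$ becomes $t\mu^2V-\partial_\sigma V+\mu^m+o(|\sigma|)$ on the unit ball, where $\partial_\sigma$ is the derivative with respect to the parameters in the direction $\sigma$. The function $V$ and its $n+1$ derivatives with respect to the parameters are linearly independent on this ball. Therefore $\delta(z)\ge cT\mu^2-C\mu^m\ge\mu^2$ if $T$ is large, which proves the claim.

Finally, let $\cZ$ be a family of $k'$ peaks. If $k'\le k/2$, then $\cD(u,\cZ)\ge|E(u)-k'\beta|\ge ck$. Otherwise $\cD(u,\cZ)\ge k'\mu^2\ge\frac12k^{\frac{n-6}{n-2}}$. Since $E(u)\asymp k$, the theorem follows.
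\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
We keep the notation of Section~\ref{Sec2}. Let $\tau$ be small. We choose $r=r(\tau)$ such that, in normal coordinates on any ball of radius $r$, the metric and the kernel $G$ are within a factor $1\pm\tau$ of the Euclidean metric and the Newtonian kernel. The open sets
$$\Omega_i:=\Big\{y\in B(\xi_i,r):\ |u-U_i|<\tau U_i\ \text{ and }\ \sum_{j\ne i}U_j<\tau U_i\Big\}$$
are disjoint. We identify $\Sp$ with $\R^n\cup\{\infty\}$ by means of $V_{(0,1)}$, and we set $\pi_i:=\mu_i^{-1}\exp_{\xi_i}^{-1}$. Then $\pi_i^*g_\Sp=(1+O(\tau))g_u$ on $\Omega_i$. By Chebyshev's inequality, \eqref{Standard}, and \eqref{Inter},
$$\int_{M\setminus\Omega_i}U_i^{2^*}\le C_\tau\Big(\mu_i^n+\delta(z_i)+\sum_{j\ne i}Q_{ij}\Big)\le C_\tau D_i.$$
Hence both $\Vol_{g_u}(\Omega_i)$ and $\Vol_{g_\Sp}(\pi_i(\Omega_i))$ are at least $\beta-C_\tau D_i$. Point~(i) follows from \eqref{Sum} and $E\le k\beta+C\cR$, after renaming $\tau$.

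We turn to (ii). For a bounded function $F\ge0$ and $t>0$, let $\nu(F,t)$ be the maximal dimension of a subspace of $H^1(M)$ whose nonzero elements satisfy $t\|f\|^2<\int Ff^2$. This is also the number of eigenvalues of $F^{1/2}GF^{1/2}$ which are larger than $t$. The Cwikel--Lieb--Rozenblum inequality (see~\cite{LevSol}) states that $\nu(F,t)\le Ct^{-n/2}\int F^{n/2}$. The identity
$$\int|\nabla v|_{g_u}^2\,dv_{g_u}=\|uv\|^2-\int(u^{p-1}+a)(uv)^2$$
shows that $\cN(g_u,\lambda)=\nu(F,1)$, where $F:=(1+\lambda)u^{p-1}+a$.

Given $\tau'>0$, let $I$ be the set of indices $i$ such that $\Vol_{g_\Sp}(\Sp\setminus\pi_i(\Omega_i))\le\tau'$. Let $\Omega:=\bigcup_{i\in I}\Omega_i$ and $F_0:=(1+\lambda)u^{p-1}\one_\Omega$. By (i) and \eqref{Main}, with constants depending on $\lambda$, $\tau$, and $\tau'$, we have $|I|=E/\beta+O(\cR)$ and $\int(F-F_0)^{n/2}=O(1+\cR)$. Therefore
$$\nu(F_0,1)\le\cN(g_u,\lambda)\le\nu(F_0,1-\tau)+\nu(F-F_0,\tau)\le\nu(F_0,1-\tau)+O(1+\cR).$$
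The operator $F_0^{1/2}GF_0^{1/2}$ on $L^2(\Omega)$ is unitarily equivalent to the operator with kernel $(1+\lambda)G(y,y')/(u(y)u(y'))$ on $\bigoplus_{i\in I}L^2(\Omega_i,dv_{g_u})$. On $\Omega_i$, we have
$$u^{-1}\sum_{j\ne i}G(u^p\one_{\Omega_j})\le CU_i^{-1}\sum_{j\ne i}U_j\le C\tau.$$
By Schur's test, the off-diagonal part of this operator has norm at most $C_\lambda\tau$. Up to a factor $1+O(\tau)$, the $i$--th diagonal block has the same kernel and the same measure as the compression to $\pi_i(\Omega_i)$ of $\mathcal K:=(1+\lambda)(\Delta_{g_\Sp}+1)^{-1}$. Since $\mathcal K$ is compact, this compression is within $\tau$ of $\mathcal K$ in norm if $\tau'=\tau'(\lambda,\tau)$ is small. After extension by zero, our operator is thus within $C_\lambda\tau$ of the direct sum of $|I|$ copies of $\mathcal K$. As 1 is not in the spectrum of $\mathcal K$, we get $\nu(F_0,1)=\nu(F_0,1-\tau)=|I|\,\cN(g_\Sp,\lambda)$ for $\tau=\tau(\lambda)$ small. This proves (ii).
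\end{proof}

\appendix

\section{A quadratic form estimate between the peaks}\label{App}

We use the inequality of Fefferman and Phong (see~\cite{ChiFra,Fef}): for $1<t\le n/2$, every measurable function $F\ge0$, and every $f\in H^1(M)$,
\begin{equation}\label{FP}
\int Ff^2\le C_t\sup_{x\in M,\ 0<r\le1}\Big(r^{2t-n}\int_{B(x,r)}F^t\Big)^{1/t}\|f\|^2.
\end{equation}
On a closed manifold, it follows from the Euclidean statement by a partition of unity.

\begin{proof}[Proof of Proposition~\ref{Pr1}]
We apply \eqref{FP} with $F=u^{p-1}\one_{M\setminus\cH}$ and $t=5/4$, so that $\gamma:=(p-1)t<p$. We fix a ball $B=B(x,r)$ with $r\le1$ and set $v:=r^mu$. Then
$$r^{2t-n}\int_BF^t=r^{-n}\int_{B\setminus\cH}v^\gamma,\quad\text{while}\quad r^{-n}\int_Bv^p\le C$$
by \eqref{Morrey}. For $T>1$, the sets $\{v\le1/T\}$ and $\{v\ge T\}$ contribute at most $CT^{-\gamma}$ and $CT^{\gamma-p}$ respectively.

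Let $S:=\{y\in B\setminus\cH:\ 1/T<v(y)<T\}$. For $y\in S$, we have $T^{-1/m}r<\ell(y)<T^{1/m}r$, and so
$$\int_{B(y,T^{-1/m}r)}u^p<\kappa\,\ell(y)^m\le\kappa Tr^m.$$
Since $S$ is covered by at most $C_T$ such balls, $r^{-n}\int_Sv^\gamma\le T^{p-\gamma}r^{-m}\int_Su^p\le C_T\kappa$. Altogether,
$$r^{2t-n}\int_BF^t\le C\big(T^{-\gamma}+T^{\gamma-p}\big)+C_T\kappa.$$
Choosing first $T$ large and then $\kappa$ small, we obtain \eqref{Form}.

Finally, suppose that $\ell(x)\le1$ and $u\le2^mu(x)$ in $B(x,\ell(x))$. Then $|\Delta_gu|\le C\ell(x)^{-2}u$ in this ball. By the Harnack inequality, $u\ge cu(x)$ in $B(x,\ell(x)/2)$, so that $\int_{B(x,\ell(x))}u^p\ge c\,\ell(x)^m$. Hence $x\in\cH$ if $\kappa$ is small. This completes the proof of Proposition~\ref{Pr1}.
\end{proof}

\end{document}
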